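\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\sma}{\wedge}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\title[On the size of the stable stems]{On the size of the stable stems and the \texorpdfstring{$\tmf$}{tmf}-based Adams spectral sequence}
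\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at every prime $p$, the sum of the $p$-ranks of the first $N$ stable homotopy groups of spheres is $\exp(\Theta(\log^3N))$. This is the rate of growth conjectured by Burklund, and it holds for every nonzero finite $p$-local spectrum. We also show that almost all of this rank lies in filtration at least $N^{1/18}$ in the $\tmf$-based Adams spectral sequence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines how fast the stable homotopy groups of spheres grow, up to a constant in the exponent. We come to this question from Mahowald's program of resolving the sphere by $bo$ and by $\tmf$. The appeal of these resolutions is that they gather large families of elements onto a few lines. Mahowald did this for the $v_1$-periodic elements using $bo$ \cite{Mahowald81}. Culver and VanKoughnett \cite{CV} computed the $K(1)$-local co-operations of $\tmf$, and deduced that the $K(1)$-local $\tmf$-based Adams spectral sequence for the sphere lives on the $0$- and $1$-lines. Beaudry, Behrens, Bhattacharya, Culver and Xu \cite{BBBCX} used the $\tmf$-resolution to study the telescope conjecture at height $2$.

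One would like to know how much of $\pi_*S$ the low lines of such a resolution can see. This requires knowing how much of $\pi_*S$ there is. For a prime $p$ and a bounded below spectrum $X$ of finite type, put
\[
r(X;N)=\sum_{k\le N}\dim_{\F_p}(\pi_kX\otimes\F_p).
\]
The earlier results on $r(S;N)$ of which we are aware leave a wide gap.
\begin{enumerate}
\item The \textit{image of $J$} gives a lower bound which is linear in $N$.
\item The \textit{Adams $E_2$-page} gives the upper bound $\exp(O(\log^3N))$. This is due to Burklund \cite{Burklund}, who conjectured that it is the true rate of growth. He showed that a lower bound of the same shape would follow from a precise conjectural description, due to Mahowald, Ravenel and Shick \cite{MRS}, of the failure of the telescope conjecture at all heights.
\item The \textit{telescope conjecture} was then disproved by Burklund, Hahn, Levy and Schlank \cite{BHLS}, by a method which does not yield that description. With Carmeli and Yanovski, they announced the consequence that the average rank $r(S;N)/N$ is unbounded.
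\end{enumerate}

Our main result is the conjectured lower bound, with no hypotheses.

\begin{thmalph}\label{thm: main}
Let $p$ be any prime, and let $X$ be a nonzero finite $p$-local spectrum, for example the $p$-local sphere. Write $L=\log_pN$. Then, as $N\to\infty$,
\[
\tfrac{2}{75}L^3-O(L^2\log L)\;\le\;\log_p r(X;N)\;\le\;\tfrac16L^3+O(L^2).
\]
In particular, $r(X;N)=\exp(\Theta(\log^3N))$.
\end{thmalph}

The new part is the lower bound. Its constant $2/75$ is the one obtained conditionally in \cite{Burklund}. It follows that the $p$-rank of $\pi_kS$ is not bounded by any polynomial in $k$. The same holds for the group of homotopy $k$-spheres: in infinitely many dimensions $k$, the sphere $S^k$ has at least $\exp(\exp(c\log^3k))$ smooth structures, for a constant $c>0$ (Corollary \ref{cor: exotic}).

We can now answer the question about resolutions. For a ring spectrum $E$, let $F^s_E\pi_kS$ be the subgroup of the $p$-local $k$-stem consisting of the elements of $E$-Adams filtration at least $s$.

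\begin{thmalph}\label{thm: ASS}
Let $p$ be any prime, let $E$ be $\tmf$, $bo$ or $MU$, and let $s=\lceil N^{1/18}\rceil$. For all sufficiently large $N$,
\[
\sum_{k\le N}\dim_{\F_p}\big((\pi_kS/F^s_E\pi_kS)\otimes\F_p\big)\;\le\; r(S;N)^{0.99}.
\]
In particular, the $E_\infty$-page of the $E$-based Adams spectral sequence for the sphere has a nonzero class of stem at most $N$ and filtration at least $N^{1/18}$.
\end{thmalph}

So the two-line behavior found $K(1)$-locally in \cite{CV} is very far from typical. The proportion of the first $N$ stems which is seen on the first $N^{1/18}$ lines tends to zero. For $E=MU$, the theorem gives a polynomial lower bound on the vanishing curve of the Adams--Novikov $E_\infty$-page.

Let us describe the proof of Theorem \ref{thm: main}. If a connective spectrum has few cells and a great deal of homotopy, then the sphere has a great deal of homotopy. We construct such spectra as modules over Mahowald's Thom spectra $y(n)$. The triple loop space $\Omega^3S^{2p^n+1}$ acts on $y(n)$ with homotopy orbits $H\F_p$. This gives $y(n)$ a multiplicative filtration whose associated graded has homotopy $H_*(\Omega^3S^{2p^n+1};\F_p)$, graded by Snaith weight. Say that a class of degree $k$ and weight $w$ has \emph{defect} $2p^nw-k$. Every differential raises the defect by more than $2p^n$. We pass to a quotient of the associated graded in which all defects lie between $0$ and $2p^n-1$. This one inequality shows both that the quotient lifts to a $y(n)$-module, and that the spectral sequence of the lift collapses. If $n$ is about $2L/5$, the quotient can be chosen to have about $p^{2L^3/75}$ independent homotopy classes and only $p^{O(L^2)}$ cells in degrees at most $p^L$.

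Several ingredients come from earlier work. The action of the triple loop space on $y(n)$, and the comparison of $\pi_*y(n)$ with its homology, are due to Mahowald, Ravenel and Shick \cite{MRS}. Our quotients are modeled on the truncated polynomial algebras which they predict in $v_n^{-1}\pi_*y(n)$. The idea of bounding $\pi_*S$ from below by letting the height grow with $N$ is Burklund's \cite{Burklund}. Our contribution is to realize a large finite part of the predicted answer as the entire homotopy of a $y(n)$-module. We never invert $v_n$, so the long differentials which could not be excluded in \cite{MRS} do not arise. We also make no use of \cite{BHLS}.

As a final remark, we record what is not proved here. The two constants in Theorem \ref{thm: main} do not agree. The lower bound is cumulative: it produces a large stem in every interval $[\sqrt N,N]$ with $N$ large, but says nothing about a prescribed stem. The conjecture of \cite{MRS} itself is not settled by our argument.

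\subsection{Outline of the paper}

In Section \ref{sec: filtered}, we give a criterion for a graded module to lift to a module over a filtered ring spectrum. In Section \ref{sec: yn}, we construct the filtration on $y(n)$. In Section \ref{sec: modules}, we combine the two to build $y(n)$-modules with prescribed homotopy. Theorem \ref{thm: main} is proved in Section \ref{sec: size}, and Theorem \ref{thm: ASS} in Section \ref{sec: tmf}. The appendix states the classical calculations of free $E_2$- and $E_3$-algebras that we use.

\subsection{Notation and conventions}

\textit{A prime $p$ is fixed, and all spectra are implicitly $p$-localized.} Implied constants may depend on $p$, and on the spectra $X$ and $E$ in the theorems above. We also use the following conventions.
\begin{itemize}
\item $\Sp$ is the $\infty$-category of $p$-local spectra, with unit $S$. Rings are $E_1$-rings unless more structure is specified. We write $\F_p$ for the Eilenberg--Mac Lane spectrum, and $H_*$ for mod $p$ homology.
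\item A spectrum is $k$-connective if its homotopy vanishes in degrees below $k$.
\item The \textbf{rank} of a finitely generated $\Z_{(p)}$-module $G$ is $\dim_{\F_p}G/p$. Rank is subadditive in extensions and does not increase on passing to subquotients.
\item $h(M;N)=\sum_{k\le N}\dim_{\F_p}H_kM$.
\item $\Lambda(\dots)$ denotes an exterior algebra over $\F_p$.
\end{itemize}

\section{Filtered rings and modules}\label{sec: filtered}

In this section we recall minimal cell structures on graded modules, and then prove a lifting criterion. The proof is an obstruction argument of the kind introduced by Toda \cite{Toda}.

\subsection{Background on filtered spectra}

A \textbf{filtered spectrum} $Z$ is a diagram
\[
\cdots\to Z_{w+1}\to Z_w\to Z_{w-1}\to\cdots
\]
indexed by the integers. It has an underlying spectrum $|Z|=\colim Z_w$, and an associated graded spectrum $\gr Z$ with $\gr_wZ=Z_w/Z_{w+1}$. Both functors preserve colimits and are symmetric monoidal for Day convolution. We call $w$ the \textbf{weight}. For a graded spectrum $P$, we write $\pi_{k,w}P$ for the $k$th homotopy group of the weight $w$ part.

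Let $S^{k,w}$ be the filtered spectrum which is $S^k$ in weights at most $w$ and zero above. Homotopy classes of maps $S^{k,w}\to Z$ are the elements of $\pi_kZ_w$. We write $\Sigma^{k,w}$ for the smash product with $S^{k,w}$, or with $\gr S^{k,w}$.

\begin{defn}
A filtered spectrum $Z$ is \textbf{convergent} if the connectivity of $Z_w$ tends to infinity with $w$.
\end{defn}

\begin{lem}\label{lem: vanishing}
Suppose that $Z$ is convergent and that $\pi_{k,v}\gr Z=0$ for all $v\ge w$. Then $\pi_kZ_w=0$.
\end{lem}

\begin{proof}
The map $\pi_kZ_{v+1}\to\pi_kZ_v$ is surjective for all $v\ge w$, and its source is zero for large $v$.
\end{proof}

\begin{defn}
A graded ring spectrum $A$ is \textbf{connected} if it is connective and $\pi_{0,*}A$ is $\F_p$, concentrated in weight $0$. In this case truncation gives a ring map $A\to\F_p$. For a connective graded left $A$-module $P$, put
\[
C_{k,w}(P)=\pi_{k,w}(\F_p\sma_AP).
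\]
Say that $P$ has \textbf{finite type} if $C_{k,*}(P)$ is finite-dimensional for each $k$.
\end{defn}

\begin{lem}\label{lem: cells}
Let $A$ be connected, and let $P$ be a connective graded $A$-module. There is a sequence $0=P^{-1}\to P^0\to P^1\to\cdots$ of modules over $P$ such that
\begin{enumerate}
\item $P^k$ is obtained from $P^{k-1}$ by attaching one cell $\Sigma^{k,w}A$ for each element of a basis of $C_{k,w}(P)$, for all $w$;
\item $P/P^k$ is $(k+1)$-connective.
\end{enumerate}
In particular, $\pi_{j,*}P^k\cong\pi_{j,*}P$ for $j<k$.
\end{lem}

\begin{proof}
Suppose inductively that $P/P^{k-1}$ is $k$-connective, and that $C(P)\to C(P/P^{k-1})$ is an isomorphism in degrees at least $k$. Since $A$ is connected, $\pi_{k,*}(P/P^{k-1})\cong C_{k,*}(P)$. A homogeneous basis of this vector space gives a map from a free module to $P/P^{k-1}$. Let $P^k$ be its pullback along $P\to P/P^{k-1}$. Then $P/P^k$ is the cofiber of the map from the free module, so it satisfies the inductive hypothesis with $k+1$ in place of $k$.
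\end{proof}

\subsection{Lifting modules}

Fix a positive integer $d$. The \textbf{defect} of the bidegree $(k,w)$, or of a class in that bidegree, is $dw-k$. It is additive under products.

\begin{prop}\label{prop: lifting}
Let $Y$ be a convergent filtered ring spectrum such that $A=\gr Y$ is connected. Let $P$ be a connective graded left $A$-module of finite type. Suppose that
\begin{enumerate}
\item[(a)] $C_{*,*}(P)$ is concentrated in nonnegative defects;
\item[(b)] $\pi_{*,*}P$ is concentrated in defects $0,1,\dots,d-1$.
\end{enumerate}
Then there is a connective left $|Y|$-module $M$, built from exactly $\dim C_{k,*}(P)$ cells $\Sigma^k|Y|$ for each $k$, such that
\[
\pi_kM\cong\bigoplus_w\pi_{k,w}P\quad\text{for all }k.
\]
\end{prop}

\begin{proof}
Choose $P^k$ as in Lemma \ref{lem: cells}. We construct filtered $Y$-modules $M^k$, each with finitely many cells, together with equivalences of $A$-modules $\gr M^k\simeq P^k$. Any such $M^k$ is convergent, because $Y$ is. Begin with $M^{-1}=0$.

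Given $M^k$, consider a cell of $P^{k+1}$ of bidegree $(k+1,w)$, with attaching map $\alpha\in\pi_{k,w}P^k$. There is an exact sequence
\[
\pi_kM^k_w\to\pi_{k,w}P^k\to\pi_{k-1}M^k_{w+1}.
\]
By (a),  $dw-(k+1)\ge0$. So for $v\ge w+1$, the bidegree $(k-1,v)$ has defect at least $d+2$. By (b),
\[
\pi_{k-1,v}\gr M^k\cong\pi_{k-1,v}P=0\quad\text{for }v\ge w+1.
\]
Lemma \ref{lem: vanishing} gives $\pi_{k-1}M^k_{w+1}=0$. Thus $\alpha$ lifts to a map $\Sigma^{k,w}Y\to M^k$. Choose such a lift for each of the finitely many cells of degree $k+1$, and let $M^{k+1}$ be the cofiber of their sum. Since $\gr$ is exact, $\gr M^{k+1}\simeq P^{k+1}$.

Put $M=\colim_k|M^k|$. It has the stated cells. Each $Y_w$ is connective by Lemma \ref{lem: vanishing}, so $|Y|$ and $M$ are connective.

It remains to compute $\pi_kM$ for $k\ge0$. Let $Z=M^{k+2}$. Then $\pi_kM=\pi_k|Z|$, and $\gr Z$ has the same homotopy as $P$ in degrees at most $k+1$. Let $w$ be the unique integer with $0\le dw-k<d$.

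If $v>w$, the bidegrees $(k,v)$ and $(k-1,v)$ have defect at least $d$. Hence $\pi_kZ_{w+1}=\pi_{k-1}Z_{w+1}=0$, and $\pi_kZ_w\cong\pi_{k,w}P$.

If $v<w$, the bidegrees $(k,v)$ and $(k+1,v)$ have negative defect. Hence $\pi_kZ_{v+1}\to\pi_kZ_v$ is an isomorphism. We conclude that $\pi_k|Z|\cong\pi_{k,w}P$. By (b), no other weight of $P$ has homotopy in degree $k$.
\end{proof}

\section{The spectrum \texorpdfstring{$y(n)$}{y(n)}}\label{sec: yn}

From now on, $n\ge1$ and
\[
d=2p^n.
\]
In this section we recall $y(n)$ and the action on it of $\Omega^3S^{d+1}$, following \cite{MRS}. We will need the resulting filtration to be multiplicative, so we construct it in detail.

\subsection{The Thom spectrum}

Let $f:\Omega^2S^3\to BGL_1(S)$ be the double loop map extending the loop given by the unit $1-p\in\Z_{(p)}^\times$. By a theorem of Mahowald for $p=2$ and of Hopkins for odd $p$, its Thom spectrum is $\F_p$; see \cite{Mahowald79} and \cite[Section 5]{ACB}. (This is often stated over the $p$-complete sphere. There is no difference, since the Thom spectrum is a ring in which $p=0$.)

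Let
\[
H:\Omega S^3\to\Omega S^{d+1}
\]
be the $p^n$th James--Hopf map, and let $W$ be its fiber. The space $W$ is $p$-locally the James construction $J_{p^n-1}S^2$.

\begin{defn}
The ring spectrum $y(n)$ is the Thom spectrum of the restriction of $f$ to $\Omega W$.
\end{defn}

It is connective, and its homology is \cite{MRS}
\[
H_*y(n)\cong
\begin{cases}
\F_2[\xi_1,\dots,\xi_n],&p=2,\\
\F_p[\xi_1,\dots,\xi_n]\otimes\Lambda(\tau_0,\dots,\tau_{n-1}),&p\text{ odd},
\end{cases}
\]
with all generators in positive degrees. We only use the consequence
\begin{equation}\label{eq: homology yn}
h(y(n);N)\le(2N+2)^n.
\end{equation}

Let $R=\Sigma^\infty_+\Omega^3S^{d+1}$. This is an $E_3$-ring, augmented over $S$. By May's approximation theorem \cite{May}, $\Omega^3S^{d+1}$ is the free $E_3$-space on the connected pointed space $S^{d-2}$. Writing $\PP_3$ for the free $E_3$-algebra functor, we therefore have
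\begin{equation}\label{eq: Snaith}
R\simeq\PP_3(S^{d-2})=\bigvee_{w\ge0}D_w,
\end{equation}
and the augmentation is the map sending the generator to zero. The $w$th extended power $D_w$ is $w(d-2)$-connective.

\begin{prop}\label{prop: R-algebra}
The spectrum $y(n)$ is an $E_1$-algebra in $R$-modules, and there is an equivalence of rings $y(n)\sma_RS\simeq\F_p$.
\end{prop}

\begin{proof}
Put $B=\Omega^2S^{d+1}$, regarded as the loop space of $\Omega S^{d+1}$. Then $\Omega H:\Omega^2S^3\to B$ is a map of $E_1$-groups. Give $\Fun(\Omega^2S^3,\Sp)$ and $\Fun(B,\Sp)$ their Day convolution monoidal structures. The functors
\[
\Fun(\Omega^2S^3,\Sp)\xrightarrow{(\Omega H)_!}\Fun(B,\Sp)\xrightarrow{\colim}\Sp
\]
are left Kan extensions along $E_1$-maps, so they are monoidal.

The local system of spheres classified by $f$ is a monoidal functor, hence an algebra for Day convolution. Let $\mathcal Y$ be its image in $\Fun(B,\Sp)$. This is again an algebra. Its value at the base point is the colimit of $f$ over the fiber $\Omega W$, which is $y(n)$. Its colimit over $B$ is the Thom spectrum of $f$, which is $\F_p$.

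Since $B$ is connected, the unit of $\Fun(B,\Sp)$ is a compact generator. It corepresents evaluation at the base point, and its endomorphism $E_2$-ring is $\Sigma^\infty_+\Omega B=R$. So evaluation at the base point gives a monoidal equivalence $\Fun(B,\Sp)\simeq\Mod_R$, by the monoidal Schwede--Shipley theorem \cite[Section 7.1.2]{HA}. Under this equivalence, the colimit functor is base change along the augmentation $R\to S$. The algebra $\mathcal Y$ thus gives the required structure on $y(n)$.
\end{proof}

\subsection{The weight filtration}

\begin{prop}\label{prop: filtration}
There is a filtered ring spectrum $Y$ with the following properties.
\begin{enumerate}
\item $Y_0\simeq|Y|\simeq y(n)$.
\item $Y_w$ is $w(d-2)$-connective. In particular, $Y$ is convergent.
\item As a graded ring spectrum, $\gr Y$ is equivalent to the free graded $E_3$-$\F_p$-algebra $A$ on a class $u$ of bidegree $(d-2,1)$. In particular, $\gr Y$ is connected.
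\end{enumerate}
\end{prop}

\begin{proof}
Regard $R$ as the filtered $E_3$-ring $\PP_3(S^{d-2,0})$, and let $R'=\PP_3(S^{d-2,1})$. By \eqref{eq: Snaith}, $R'_w=\bigvee_{v\ge w}D_v$ for $w\ge0$. The canonical map $S^{d-2,0}\to S^{d-2,1}$ induces a map of filtered $E_3$-rings $R\to R'$, which is an equivalence in weights at most $0$.

Base change along this map is monoidal. By Proposition \ref{prop: R-algebra},
\[
Y=y(n)\sma_RR'
\]
is therefore a filtered ring spectrum. We have $Y_w=y(n)\sma_RR'_w$, and both $R$ and $y(n)$ are connective. This gives (1) and (2), since $d-2>0$.

The map $S^{d-2,0}\to S^{d-2,1}$ is zero on associated graded objects. So the map of graded $E_3$-rings $R\to\gr R'$ factors through the augmentation $R\to S$. We obtain equivalences of graded rings
\[
\gr Y\simeq y(n)\sma_R\gr R'\simeq(y(n)\sma_RS)\sma\gr R'\simeq\F_p\sma\PP_3(\gr S^{d-2,1})=A.
\qedhere
\]
\end{proof}

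The homotopy of $A$ is the homology of $\Omega^3S^{d+1}$. By Theorem \ref{thm: Cohen}, it is a tensor product of algebras
\begin{equation}\label{eq: homotopy of A}
\pi_{*,*}A=\bigotimes_{i\ge0}\F_p[u_i]\otimes\bigotimes_{i\ge1,\ j\ge0}T_{i,j}.
\end{equation}
Here $T_{i,j}=\Lambda(x_{i,j})\otimes\F_p[y_{i,j}]$ if $p$ is odd. If $p=2$, then $T_{i,j}=\F_2[x_{i,j}]$, and we put $y_{i,j}=x_{i,j}^2$. In both cases, $T_{i,j}$ is free over $\F_p[y_{i,j}]$ on $1$ and $x_{i,j}$, and the gradings are as follows.
\begin{equation}\label{eq: table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
&\text{degree}&\text{weight}&\text{defect}\\ \hline
u_i&dp^i-2&p^i&2\\
x_{i,j}&p^j(dp^i-2)-1&p^{i+j}&2p^j+1\\
y_{i,j}&p^{j+1}(dp^i-2)-2&p^{i+j+1}&2p^{j+1}+2
\end{array}
\end{equation}
The important feature of this table is that the defects depend on neither $n$ nor $i$.

\begin{rmk}
The weight $w$ part of $\pi_{*,*}A$ has defects between $0$ and $2w$. In degrees below $d(p^n-1)$, only weights $w<p^n$ occur, so all defects are less than $d$. The end of the proof of Proposition \ref{prop: lifting} then shows that
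\[
\pi_ky(n)\cong H_k(\Omega^3S^{d+1})\quad\text{for }k<d(p^n-1)-1.
\]
Together with \eqref{eq: homology yn} and Lemma \ref{lem: counting} below, this already gives a lower bound of the shape in Theorem \ref{thm: main}, with the constant $1/48$. The modules of the next section let us work beyond this range of degrees.
\end{rmk}

\section{Modules over \texorpdfstring{$y(n)$}{y(n)}}\label{sec: modules}

Fix a sequence $J=(J_1,J_2,\dots)$ of nonnegative integers, all but finitely many of which are zero. For $0\le j<J_i$, put
\[
e_{i,j}=p^{J_i-1-j}.
\]
We first construct an $A$-module whose homotopy is a finite quotient of \eqref{eq: homotopy of A}, and then lift it to $y(n)$.

\subsection{The graded module}

Let $A_i$ be the free graded $E_2$-$\F_p$-algebra on a class in the bidegree of $x_{i,J_i}$. Let $A_i\to A$ be the $E_2$-map sending the generator to $x_{i,J_i}$. Consider the following three families of $A$-modules:
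\begin{enumerate}
\item[(i)] the cofibers $A/u_i$, for $i\ge0$;
\item[(ii)] the cofibers $A/y_{i,j}^{e_{i,j}}$, for $i\ge1$ and $0\le j<J_i$;
\item[(iii)] the modules $A\sma_{A_i}\F_p$, for $i\ge1$.
\end{enumerate}
Each receives a map from $A$. For each $k$, all but finitely many of these maps have $k$-connective cofiber.

\begin{defn}
Enumerate the modules (i)--(iii). Let $P(J)$ be their smash product over the $E_3$-ring $A$, that is, the colimit of the finite partial products.
\end{defn}

If $z$ has bidegree $(k,w)$, we write $\sigma z$ for a class of bidegree $(k+1,w)$.

\begin{prop}\label{prop: P(J)}
The module $P(J)$ is connective and of finite type. There are isomorphisms of bigraded vector spaces
\begin{align}
\pi_{*,*}P(J)&\cong\bigotimes_{i\ge1,\ 0\le j<J_i}T_{i,j}/(y_{i,j}^{e_{i,j}}),\label{eq: homotopy of P}\\
C_{*,*}(P(J))&\cong\bigotimes_{i\ge0}\Lambda(\sigma u_i)\otimes\bigotimes_{i\ge1,\ 0\le j<J_i}\Lambda\big(\sigma(y_{i,j}^{e_{i,j}})\big)\otimes\bigotimes_{i\ge1}\F_p[\sigma x_{i,J_i}].\label{eq: cells of P}
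\end{align}
\end{prop}

\begin{proof}
The classes $u_i$ and $y_{i,j}$ are not zero divisors. So the homotopy of a module of type (i) is obtained from \eqref{eq: homotopy of A} by replacing the factor $\F_p[u_i]$ with $\F_p$. For type (ii), one replaces $T_{i,j}$ with $T_{i,j}/(y_{i,j}^{e_{i,j}})$.

By Corollary \ref{cor: column}, $\pi_{*,*}A_i$ maps isomorphically onto the factor $\bigotimes_{j\ge J_i}T_{i,j}$. Thus $\pi_{*,*}A$ is free over $\pi_{*,*}A_i$. The homotopy of a module of type (iii) is obtained by replacing this factor with $\F_p$.

Different modules in our list alter disjoint sets of tensor factors of $\pi_{*,*}A$. Hence all higher $\Tor$ groups vanish in the K\"unneth spectral sequences for the successive partial products. Passing to the colimit gives \eqref{eq: homotopy of P}.

The truncation $A\to\F_p$ is an $E_3$-map, so the functor $\F_p\sma_A-$ is monoidal. It also preserves colimits. It takes the cofiber of a class $z$ of positive degree to a module with homotopy $\Lambda(\sigma z)$. It takes $A\sma_{A_i}\F_p$ to $\F_p\sma_{A_i}\F_p$, whose homotopy is $\F_p[\sigma x_{i,J_i}]$ by Lemma \ref{lem: bar}. This gives \eqref{eq: cells of P}. The generators there have positive degrees, and only finitely many lie below any given degree.
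\end{proof}

\subsection{Realizing the graded module}

\begin{thm}\label{thm: realization}
Suppose that
\begin{equation}\label{eq: hypothesis}
3\sum_{i\ge1}J_i\,p^{J_i}<2p^n.
\end{equation}
Then there is a connective left $y(n)$-module $M(J)$ with the following properties.
\begin{enumerate}
\item Its homotopy is a graded $\F_p$-vector space of total dimension $\prod_i2^{J_i}p^{\binom{J_i}{2}}$.
\item Its homotopy vanishes in degrees greater than $2p^n\sum_iJ_i\,p^{i+J_i}$.
\item If $N=p^L$ for a positive integer $L$, then
\[
h(M(J);N)\le2^{\sum_iJ_i}\,(2N+2)^{L+n}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We apply Proposition \ref{prop: lifting} to the filtered ring $Y$ of Proposition \ref{prop: filtration} and the module $P(J)$.

Passing from $z$ to $\sigma z$ lowers the defect by one. By \eqref{eq: table}, every generator in \eqref{eq: cells of P} therefore has positive defect. This is condition (a).

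For condition (b), note that $T_{i,j}/(y_{i,j}^{e_{i,j}})$ has a basis of monomials $x_{i,j}^ay_{i,j}^b$ with $0\le a\le1$ and $0\le b<e_{i,j}$. The class $x_{i,j}$ has smaller defect and smaller weight than $y_{i,j}$. So each of these monomials satisfies
\[
0\le\text{defect}\le e_{i,j}(2p^{j+1}+2)\le3p^{J_i},
\qquad
\text{weight}\le e_{i,j}\,p^{i+j+1}=p^{i+J_i}.
\]
For each $i$ there are $J_i$ such factors in \eqref{eq: homotopy of P}. The defects in $\pi_{*,*}P(J)$ thus lie between $0$ and $3\sum_iJ_ip^{J_i}$. This is less than $d$ by \eqref{eq: hypothesis}.

Let $M(J)$ be the resulting $y(n)$-module. Property (1) follows from \eqref{eq: homotopy of P}, since
\[
\prod_{0\le j<J_i}2e_{i,j}=2^{J_i}p^{\binom{J_i}{2}}.
\]
Property (2) follows from the bound on weights, since a class of weight $w$ and nonnegative defect has degree at most $dw$.

For (3), we count the monomials of degree at most $N$ in \eqref{eq: cells of P}. The class $\sigma u_i$ has degree at least $p^{i+1}$, and $\sigma x_{i,J_i}$ has degree at least $p^i$. So at most $L$ generators of each of these two kinds can occur. It follows that $M(J)$ has at most
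\[
2^L\cdot2^{\sum_iJ_i}\cdot(N+1)^L
\]
cells $\Sigma^ky(n)$ with $k\le N$. By \eqref{eq: homology yn}, each contributes at most $(2N+2)^n$ to $h(M(J);N)$. The other cells have no homology in degrees at most $N$.
\end{proof}

\section{The size of the stable stems}\label{sec: size}

We now prove Theorem \ref{thm: main}. After a suspension, we may assume that the bottom cell of $X$ is in dimension $0$. The function $r(X;N)$ is nondecreasing in $N$, and changing $L$ by a bounded amount changes $L^3$ by $O(L^2)$. So we may also assume that $N=p^L$ with $L$ an integer.

\subsection{The lower bound}

\begin{lem}\label{lem: counting}
Let $X$ be a connective spectrum with finitely generated homotopy groups, and let $M$ be a connective spectrum with finite-dimensional homology groups. Then
\[
r(X\sma M;N)\le2\,r(X;N)\,h(M;N).
\]
\end{lem}

\begin{proof}
For a connective spectrum $Z$, let $\lambda(Z)$ be the total length of the groups $\pi_kZ$ with $k\le N$. This is subadditive in cofiber sequences. The exact sequences
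\[
0\to(\pi_kZ)/p\to\pi_k(Z/p)\to(\pi_{k-1}Z)[p]\to0
\]
show that $\lambda(X/p)\le2r(X;N)$ and $r(X\sma M;N)\le\lambda(X/p\sma M)$.

Since $M$ is connective, $\lambda(X/p\sma M)$ does not change if we replace $X/p$ by its Postnikov section $\tau_{\le N}(X/p)$. This is an iterated extension of $\lambda(X/p)$ spectra of the form $\Sigma^k\F_p$ with $k\ge0$. Finally, $\lambda(\Sigma^k\F_p\sma M)\le h(M;N)$.
\end{proof}

The next lemma is only needed for spectra other than the sphere.

\begin{lem}\label{lem: free}
Let $X$ be a finite spectrum with $H_0X\ne0$, whose cells have dimensions between $0$ and $2p^n-2$. Then any left $y(n)$-module $M$ is a wedge summand of $X\sma M$.
\end{lem}

\begin{proof}
By Proposition \ref{prop: filtration}, the fiber $Y_1$ of $y(n)\to\F_p$ is $(d-2)$-connective. So $\pi_k(X\sma y(n))\to H_kX$ is surjective for $k\le d-2$. Lift a homogeneous basis of $H_*X$. This gives a map from a free right $y(n)$-module to $X\sma y(n)$, which becomes an equivalence after applying $-\sma_{y(n)}\F_p$. Its cofiber is bounded below and $\pi_0y(n)=\F_p$, so the cofiber is zero.

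Thus $X\sma M\simeq(X\sma y(n))\sma_{y(n)}M$ is a wedge of suspensions of $M$, indexed by a basis of $H_*X$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm: main}]
Put
\[
c=\lceil2\log_pL\rceil,\qquad n=\lfloor2L/5\rfloor,\qquad m=n-c,\qquad\ell=L-n-c.
\]
Take $L$ large enough that $m\ge3$ and that Lemma \ref{lem: free} applies to $X$. Note that $m\le\ell\le L$. Define
\[
J_i=\max\{0,\min\{m,\ell-i\}\}.
\]
Then
\[
\sum_iJ_i\le\binom{\ell}{2}\le\tfrac12L^2\le\tfrac12p^c.
\]
Since $J_i\le m$, we obtain
\[
3\sum_iJ_ip^{J_i}\le\tfrac32p^{c+m}=\tfrac32p^n.
\]
So \eqref{eq: hypothesis} holds, and Theorem \ref{thm: realization} provides a module $M=M(J)$.

Whenever $J_i>0$, we have $i+J_i\le\ell$. The homotopy of $M$ therefore lies in degrees at most
\[
2p^n\cdot\tfrac12p^c\cdot p^\ell=p^L=N.
\]
The sequence $J$ consists of $\ell-m$ copies of $m$, followed by $m-1,m-2,\dots,1$ and then zeros. Hence
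\[
\log_pr(M;N)\ge\sum_i\binom{J_i}{2}=(\ell-m)\binom m2+\binom m3.
\]
Here $\ell-m=\frac15L+O(1)$ and $m=\frac25L-O(\log L)$. The right-hand side is thus
\[
\left(\tfrac15\cdot\tfrac2{25}+\tfrac4{375}\right)L^3-O(L^2\log L)=\tfrac2{75}L^3-O(L^2\log L).
\]
On the other hand, $\log_ph(M;N)=O(L^2)$ by Theorem \ref{thm: realization}(3). Lemmas \ref{lem: counting} and \ref{lem: free} give
\[
r(X;N)\ge\frac{r(X\sma M;N)}{2h(M;N)}\ge\frac{r(M;N)}{2h(M;N)},
\]
and the bound follows on taking logarithms.
\end{proof}

\subsection{The upper bound}

The upper bound comes from counting monomials on a May $E_1$-page, as in \cite{Burklund}. We give a version which keeps track of the Adams--Novikov filtration, since this is needed for Theorem \ref{thm: ASS}.

For a ring spectrum $E$, let $I_E$ be the fiber of the unit $S\to E$. By definition, $F^s_E\pi_kS$ is the image of $\pi_k(I_E^{\sma s})\to\pi_kS$.

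\begin{prop}\label{prop: upper}
Let $0\le\rho\le L$ be integers, let $N=p^L$, and let $s\le p^\rho+1$. Then
\[
\sum_{k\le N}\rank(\pi_kS/F^s_{BP}\pi_kS)\le p^{\frac16(L^3-(L-\rho)^3)+O(L^2)},
\]
where the implied constant is independent of $\rho$.
\end{prop}

\begin{proof}
The sum is at most the total rank of the Adams--Novikov $E_2$-page in stems at most $N$ and filtrations at most $p^\rho$. The reduction mod $p$ of this page injects into $\Ext_{BP_*BP}(BP_*,BP_*/p)$.

Filter $BP_*/p$ by powers of the invariant ideal $(v_1,v_2,\dots)$, and then filter the quotients by degree. This bounds the dimension of these $\Ext$ groups, in each bidegree, by that of
\[
\F_p[v_1,v_2,\dots]\otimes\Ext_{\F_p[t_1,t_2,\dots]}(\F_p,\F_p).
\]
By the May spectral sequence \cite[Section 3.2]{Ravenel}, this is bounded in turn by the dimension of
\[
\F_p[v_1,v_2,\dots]\otimes\Lambda(h_{i,j})\otimes\F_p[b_{i,j}],\qquad i\ge1,\ j\ge0.
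\]
Here $h_{i,j}$ has filtration $1$ and stem $2p^j(p^i-1)-1$, while $b_{i,j}$ has filtration $2$ and stem $2p^{j+1}(p^i-1)-2$. For $p=2$ this is an additive description, with $b_{i,j}=h_{i,j}^2$.

At most $L$ of the $v_i$, and $O(L^2)$ of the $h_{i,j}$, have stem at most $N$. These generators contribute a factor $p^{O(L^2)}$ to the number of monomials.

There are $t$ generators $b_{i,j}$ with $i+j=t$, and each has stem at least $p^t$. Such a generator can occur only if $t\le L$, and then its exponent is at most $p^{\min(L-t,\rho)}$. The logarithm of the number of monomials in the $b_{i,j}$ is therefore at most
\[
\sum_{t=1}^Lt\,\big(\min(L-t,\rho)+1\big)=\tfrac16\big(L^3-(L-\rho)^3\big)+O(L^2).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm: main}]
The spectrum $I_{BP}$ is $1$-connective, so $F^{N+1}_{BP}\pi_kS=0$ for $k\le N$. Taking $\rho=L$ in Proposition \ref{prop: upper} gives the bound for the sphere. If $X$ has $b$ cells, all of nonnegative dimension, then $r(X;N)\le b\,r(S;N)$.
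\end{proof}

\subsection{Exotic spheres}

Let $\Theta_k$ be the group of homotopy $k$-spheres, and $bP_{k+1}$ the subgroup of those which bound parallelizable manifolds.

\begin{cor}\label{cor: exotic}
Let $\epsilon>0$. For all sufficiently large $N$, there is an integer $k$ with $\sqrt N<k\le N$ such that both $\pi_kS$ and $\Theta_k/bP_{k+1}$ have $p$-rank at least
\[
p^{(\frac2{75}-\epsilon)\log_p^3N}.
\]
\end{cor}

\begin{proof}
By Theorem \ref{thm: main}, $\log_pr(S;\sqrt N)\le(\frac1{48}+o(1))\log_p^3N$. Since $\frac1{48}<\frac2{75}$, at least half of $r(S;N)$ comes from stems greater than $\sqrt N$, once $N$ is large. One of these stems has rank at least $r(S;N)/2N$.

By Kervaire and Milnor \cite{KM}, $\Theta_k/bP_{k+1}$ is a subgroup of index at most $2$ in the cokernel of the $J$-homomorphism. The image of $J$ is cyclic. So the $p$-rank of $\Theta_k/bP_{k+1}$ is at least $\rank\pi_kS-2$.
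\end{proof}

\section{The \texorpdfstring{$\tmf$}{tmf}-based Adams spectral sequence}\label{sec: tmf}

Proposition \ref{prop: upper} limits the number of elements of low Adams--Novikov filtration. To apply it to $\tmf$, we use the known fact that $\tmf$ and $bo$ are $BP$-nilpotent (cf.~\cite{Mathew}), in the following form.

\begin{lem}\label{lem: comparison}
Let $E$ be $\tmf$, $bo$ or $MU$. There is an integer $a\ge1$ such that
\[
F^{as}_{BP}\pi_*S\subseteq F^s_E\pi_*S\quad\text{for all }s.
\]
\end{lem}

\begin{proof}
Let $\mathcal C$ be the class of spectra $Z$ such that $I_{BP}^{\sma a}\sma Z\to Z$ is null for some $a$. This is a thick subcategory. It contains every complex orientable ring spectrum $Z$, because $Z\to BP\sma Z$ then has a retraction.

In each case there is a finite spectrum $D$, with nonzero rational homology, such that $E\sma D$ is equivalent to a complex orientable ring spectrum:
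\begin{itemize}
\item For $\tmf$ at $p=2$, there is a complex $D$ with eight even cells and $\tmf\sma D\simeq\tmf_1(3)$ \cite{Mathew}.
\item For $\tmf$ at $p=3$, there is a complex $D$ with three even cells and $\tmf\sma D\simeq\tmf_1(2)$ \cite{Mathew}.
\item For $bo$ at $p=2$, we have Wood's equivalence $bo\sma C\eta\simeq bu$.
\item In the other cases $E$ has even homotopy, and we take $D=S$.
\end{itemize}
By the thick subcategory theorem \cite{HS}, $S$ lies in the thick subcategory generated by $D$. Hence $E\in\mathcal C$.

It follows that the composite $I_{BP}^{\sma a}\to S\to E$ is null for some $a$. So $I_{BP}^{\sma a}\to S$ factors through $I_E$. Taking the $s$th smash power of this factorization proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ASS}]
Let $s=\lceil N^{1/18}\rceil$ and $L=\lceil\log_pN\rceil$. Choose $a$ as in Lemma \ref{lem: comparison}, and let $\rho$ be the least integer with $p^\rho\ge as$. Then $\rho=L/18+O(1)$.

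The group $\pi_kS/F^s_E\pi_kS$ is a quotient of $\pi_kS/F^{as}_{BP}\pi_kS$. By Proposition \ref{prop: upper},
\[
\sum_{k\le N}\rank(\pi_kS/F^s_E\pi_kS)\le p^{\kappa L^3+O(L^2)},
\qquad
\kappa=\frac16\left(1-\Big(\frac{17}{18}\Big)^3\right)=\frac{919}{34992}.
\]
We have $\kappa<0.0263$, while $0.99\cdot\frac2{75}=0.0264$. The first assertion now follows from the lower bound in Theorem \ref{thm: main}.

In particular, once $N$ is large, $F^s_E\pi_kS\ne0$ for some $k\le N$. Since $I_E$ is $1$-connective, the $E$-Adams filtration of each stem is finite. So some quotient $F^{s'}_E\pi_kS/F^{s'+1}_E\pi_kS$ with $s'\ge s$ is nonzero. This is the required class on the $E_\infty$-page.
\end{proof}

\appendix

\section{Free \texorpdfstring{$E_2$}{E2}- and \texorpdfstring{$E_3$}{E3}-algebras}

The free $E_r$-$\F_p$-algebra on a class of degree $k>0$ is $\F_p\sma\Sigma^\infty_+\Omega^rS^{k+r}$. Its homotopy was computed by F.~Cohen \cite[Part III, Sections 1--3]{CLM}. Here we state the two cases of this calculation that were used above.

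The homotopy of an $E_{r+1}$-$\F_p$-algebra carries a natural operation $Q_r$, which is Cohen's $\xi_r$. It takes a class of degree $k$ to a class of degree $pk+(p-1)r$. If $p$ is odd, it is defined when $k+r$ is even. In that case there is a second natural operation $\beta Q_r$, Cohen's $\zeta_r$, whose value has degree one less. In a graded algebra, both operations multiply weights by $p$. On an $E_{r+2}$-algebra they are Dyer--Lashof operations.

\begin{thm}[Cohen \cite{CLM}]\label{thm: Cohen}\mbox{}
\begin{enumerate}
\item The free $E_2$-$\F_p$-algebra on a class $x$ of positive odd degree has homotopy
\[
\begin{cases}
\F_2[Q_1^jx:j\ge0],&p=2,\\
\Lambda(Q_1^jx:j\ge0)\otimes\F_p[(\beta Q_1)Q_1^jx:j\ge0],&p\text{ odd}.
\end{cases}
\]
\item In the free $E_3$-$\F_p$-algebra on a class $u$ of positive even degree, put $u_i=Q_2^iu$ for $i\ge0$. For $i\ge1$ and $j\ge0$, put
\[
x_{i,j}=
\begin{cases}
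Q_1^{j+1}u_{i-1},&p=2,\\
Q_1^j(\beta Q_2)u_{i-1},&p\text{ odd},
\end{cases}
\]
and put $y_{i,j}=(\beta Q_1)x_{i,j}$ if $p$ is odd. The homotopy of this algebra is
\[
\begin{cases}
\F_2[u_i,x_{i,j}],&p=2,\\
\F_p[u_i,y_{i,j}]\otimes\Lambda(x_{i,j}),&p\text{ odd}.
\end{cases}
\]
\end{enumerate}
\end{thm}

When $u$ has bidegree $(d-2,1)$, part (2) gives \eqref{eq: homotopy of A} and \eqref{eq: table}.

\begin{cor}\label{cor: column}
Fix $i\ge1$ and $t\ge0$. Consider the map from the free graded $E_2$-$\F_p$-algebra on a class $x$ to $A$ which sends $x$ to $x_{i,t}$. On homotopy, it is an isomorphism onto $\bigotimes_{j\ge t}T_{i,j}$.
\end{cor}

\begin{proof}
The class $x_{i,t}$ has positive odd degree. By naturality of the operations, the map sends $Q_1^jx$ to $x_{i,t+j}$. For odd $p$, it also sends $(\beta Q_1)Q_1^jx$ to $y_{i,t+j}$. Now compare the two parts of Theorem \ref{thm: Cohen}.
\end{proof}

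\begin{lem}\label{lem: bar}
Let $A'$ be the free graded $E_2$-$\F_p$-algebra on a class $x$ of positive degree. Then $\pi_{*,*}(\F_p\sma_{A'}\F_p)\cong\F_p[\sigma x]$ as bigraded vector spaces.
\end{lem}

\begin{proof}
The bar construction takes the free $E_2$-algebra on an object $V$ to the free $E_1$-algebra on $\Sigma V$ \cite[Section 5.2.2]{HA}. The latter is the wedge of the smash powers of $\Sigma V$. Forgetting weights, this is the homology of the equivalence $B\Omega^2S^{k+2}\simeq\Omega S^{k+2}$, where $k$ is the degree of $x$.
\end{proof}

\end{document}
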